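\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[a4paper,margin=29mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\B}{\mathbb B}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\EE}{\mathcal E}
\newcommand{\II}{\mathcal I}
\newcommand{\Pm}{\mathcal P}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Proj}{\operatorname{Proj}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\adj}{\operatorname{adj}}
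\newcommand{\mult}{\operatorname{mult}}
\newcommand{\Mat}{\operatorname{Mat}}

\title[Ample bundles without semipositive Schur powers]{Ample vector bundles without\\ Griffiths-semipositive Schur powers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
On every smooth projective surface, and for every $k$, we construct an ample bundle of rank two none of whose first $k$ symmetric powers has a Griffiths-semipositive metric, even a singular one. In large rank, on every projective manifold of dimension at least two, we obtain the same conclusion for all Schur powers of weight at most $k$ and for their restrictions to all surfaces. We also answer a question of Du and Xie negatively: in every dimension at least two and every multidegree, the cotangent bundle fails to be Griffiths semipositive on a nonempty open set of complete intersections.
\end{abstract}
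\maketitle

\section{Introduction}\label{sec:intro}

A smooth Hermitian metric on a holomorphic vector bundle $E$ is \emph{Griffiths positive} when its Chern curvature satisfies $\langle R(u,\bar u)e,e\rangle>0$ for all nonzero tangent vectors $u$ and fibre vectors $e$, and \emph{Griffiths semipositive} when the weak inequality holds. We also allow singular metrics, as in \cite{BP}. Thus we call $E$ \emph{semipositive} if the fibres of $E^*$ carry Hermitian seminorms, definite almost everywhere, such that $\log|s|^2$ is plurisubharmonic for every local holomorphic section $s$ of $E^*$. A bundle with a smooth Griffiths-semipositive metric is semipositive. We write $\PP(E)$ for the bundle of lines, so that $E$ is \emph{ample} when $\OO_{\PP(E^*)}(1)$ is.

Griffiths \cite{Griffiths} asked whether every ample bundle is Griffiths positive. This holds on curves, by Umemura \cite{Umemura}. Du and Xie \cite[Theorem~1.1]{DX} found an ample bundle of rank two, on the square of the elliptic curve $y^2=x^3-x$, with no smooth Griffiths-semipositive metric. Further counterexamples were given on $\PP^1\times\PP^1$ in \cite{OpenAI}, and on all Hirzebruch surfaces by Liu and Wan \cite{LW}, who also exclude Finsler metrics of semipositive Kobayashi curvature.

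Positivity can be recovered by passing to associated bundles. If $E$ is ample, then $E\otimes\det E$ is Griffiths positive \cite{Berndtsson,MT}. So are $S^jE\otimes\det E$ for all $j\ge0$, and $S^jE$ for all $j\ge j_0(E)$ \cite{LSY}. Our first result shows that counterexamples exist on every surface, and that $j_0(E)$ is unbounded even when the surface and the rank are fixed. We denote by $S^\nu E$ the Schur power attached to a partition $\nu$, and by $|\nu|$ its weight.

\begin{theorem}\label{thm:main}
Let $X$ be a smooth complex projective surface, and let $r\ge2$ and $k\ge1$. There is an ample bundle $E$ of rank $r$ on $X$ such that $S^\nu E$ is not semipositive for any partition $\nu$ with $1\le|\nu|\le k$ and with fewer than $r$ parts.

In particular, $X$ carries an ample bundle $E$ of rank two such that none of $E,S^2E,\dots,S^kE$ has a Griffiths-semipositive metric, smooth or singular.
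\end{theorem}

The theorem of Du and Xie is contained in the case $r=2$, $k=1$. In rank two the result is optimal. By \cite{LSY}, no single $E$ works for all $k$. Moreover, on any surface and for integers $j\ge1$, $l\ge0$, the bundle $S^jE\otimes(\det E)^l$ is semipositive for every ample $E$ of rank two if and only if $l\ge1$.

In large rank, the failure can be made to survive restriction to every surface in any given manifold.

\begin{theorem}\label{thm:tensor}
Let $X$ be a projective manifold of dimension at least two, and let $k\ge1$. There is an ample bundle $E$ on $X$ such that
\[
 \Hom(G,f^*E^{\otimes j})=0\qquad(1\le j\le k)
\]
for every holomorphic map $f:Z\to X$ from a compact connected complex manifold with $\dim f(Z)\ge2$, and every semipositive bundle $G$ on $Z$.
\end{theorem}

Schur powers are direct summands of tensor powers. Hence no nonzero $S^\nu E$ with $1\le|\nu|\le k$ is semipositive on any smooth surface in $X$, although each is Griffiths positive on every smooth curve.

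The third result concerns cotangent bundles. For $c\ge n$, a general complete intersection $Y\subset\PP^{n+c}$ of dimension $n$ and sufficiently large degrees has ample cotangent bundle \cite{Xie,BD}. Du and Xie \cite[Question~5.1]{DX} ask whether $\Omega^1_Y$ is then Griffiths positive. The answer is negative in the whole range.

\begin{theorem}\label{thm:ci}
Let $n\ge2$, $c\ge1$ and $d_1,\dots,d_c\ge2$. There is a nonempty analytically open set $U$ of smooth complete intersections $Y\subset\PP^{n+c}$ of multidegree $(d_1,\dots,d_c)$ such that
\[
 \Hom\bigl(G,f^*(\Omega^1_Y)^{\otimes j}\bigr)=0\qquad(1\le j<\dim f(Z))
\]
for every holomorphic map $f:Z\to Y$ from a compact connected complex manifold and every semipositive bundle $G$ on $Z$. In particular, none of $\Omega^1_Y,\dots,\Omega^{n-1}_Y$ is semipositive. If $c\ge n$ and the degrees are sufficiently large, $U$ can be chosen so that $\Omega^1_Y$ is ample for all $Y\in U$.
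\end{theorem}

The set $U$ meets every nonempty Zariski-open set, and even the complement of any countable union of proper subvarieties. When $\Omega_Y^1$ is ample the bound on $j$ is sharp for $Z=Y$, since $K_Y$ is a summand of $(\Omega^1_Y)^{\otimes n}$. One cannot ask that $U$ be dense in general: for $c\ge3n-1$ and large equal degrees, Mohsen \cite{Mohsen} constructed complete intersections with Griffiths-positive cotangent bundle, and this is an open condition.

All three proofs follow the plan introduced in \cite{DX}: an obstruction that is open in the analytic topology must meet a nonempty Zariski-open ample locus. Our obstruction is the absence of nonzero plurisubharmonic \emph{seminorms} on a dual bundle. The role of the triangle inequality in this problem was brought out in \cite{LW}; normalised limits of metrics and coordinatewise power maps are used in \cite{OpenAI}.

The new ingredients are the special members of the families. For Theorem~\ref{thm:main} the special member is a torsion-free sheaf on $\PP^2$. Smoothing it forces every limit seminorm to vanish at the singular points, and suitable pencils of curves through those points then force it to vanish everywhere. For Theorem~\ref{thm:tensor} we use syzygy bundles. For Theorem~\ref{thm:ci} we show that seminorms on tangent tensors descend along suitable cyclic covers.

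\medskip
\noindent\textbf{Plan of the paper.} Section~\ref{sec:seminorm} introduces the obstruction and proves that it is open. Theorems~\ref{thm:main}, \ref{thm:tensor} and~\ref{thm:ci} are proved in Sections~\ref{sec:surface}, \ref{sec:tensor} and~\ref{sec:ci}, which are independent of one another. Section~\ref{sec:question} records a case that we leave open.

\section{The seminorm obstruction}\label{sec:seminorm}

\subsection{Levi conditions}

Let $M$ be a complex manifold and $u:M\to[-\infty,\infty)$ an upper semicontinuous function. A \emph{test function} for $u$ at $x$ is a real $C^2$ function $\chi$ such that $u-\chi$ has a finite local maximum at $x$. For $m\ge1$, we write $u\in\Pm_m(M)$ if the Levi form of every test function has at least $m$ nonnegative eigenvalues at the point of contact.

This is the test-function form of the $q$-plurisubharmonicity of Hunt and Murray \cite{HM}, with $q=\dim M-m$. For $m=\dim M$ it is the usual characterisation of plurisubharmonic functions, the constant $-\infty$ being allowed. For $m>\dim M$ only $-\infty$ qualifies. The class $\Pm_m$ is preserved by finite maxima and by adding smooth plurisubharmonic functions.

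\begin{lemma}\label{lem:P}
\begin{enumerate}
\item[(i)] If $u_i\in\Pm_m(M)$ are locally uniformly bounded above, then their upper limit $u(x)=\limsup_{i\to\infty,\,x'\to x}u_i(x')$ lies in $\Pm_m(M)$.
\item[(ii)] Let $u\in\Pm_m(M)$, $m\ge2$, and let $D$ be a hypersurface. If $\chi$ is $C^2$ on $M$ near $x\in D$, and $(u-\chi)|_D$ has a finite local maximum at $x$, then the Levi form of $\chi$ at $x$ has at least $m-1$ nonnegative eigenvalues. If $D$ is smooth, then $u|_D\in\Pm_{m-1}(D)$; if moreover $u=-\infty$ off $D$, then $u|_D\in\Pm_m(D)$.
\item[(iii)] Let $A\subset M$ be a nowhere dense analytic set. If $u\in\Pm_m(M\setminus A)$ is locally bounded above on $M$, then its extension by upper limits lies in $\Pm_m(M)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Adding $|z-x|^4$ to $\chi$ makes a maximum at $x$ strict on a small closed ball, without changing the Levi form at $x$. Having at least a given number of nonnegative eigenvalues is a closed condition.

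For (i), pass to a subsequence for which $u_i(x_i)\to u(x)$ with $x_i\to x$. The maximum points of $u_i-\chi$ on the ball then converge to $x$, and $\chi$ is a test function for $u_i$ at these points.

For (ii), let $h$ be a local equation of $D$. As $C\to\infty$, the maximum points of $u-\chi-C|h|^2$ on the ball converge to $x$. The Levi form of $C|h|^2$ vanishes on $\ker dh$, which gives the first assertion. If $D=\{y=0\}$ in coordinates $(y,w)$, the other two follow by extending a test function $\chi(w)$ to $\chi(w)-|y|^2$.

For (iii), write $A=\{g=0\}$ locally, with $g$ a holomorphic map. Apply (i) to the functions $u+i^{-1}\log|g|^2$, extended by $-\infty$ on $A$.
\end{proof}

Suppose now that $M$ carries a line bundle $\OO(1)$ with a smooth Hermitian metric. Its local weights are denoted by $\psi$, so that $|e|^2=e^{-\psi}$ for a holomorphic frame $e$. Unit vectors in a vector bundle always refer to a fixed smooth background metric.

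\begin{definition}
Let $F$ be a holomorphic vector bundle on $M$ and $t$ a real number. An \emph{$(m,t)$-seminorm} on $F$ is an upper semicontinuous function $p:F\to[0,\infty)$ that is a seminorm on each fibre and satisfies
\[
 \log p(s)^2+t\psi\in\Pm_m
\]
for every local holomorphic section $s$. We call $F$ \emph{$(m,t)$-obstructed} if its only $(m,t)$-seminorm is zero.
\end{definition}

Changing the metric on $\OO(1)$ amounts to multiplying $p$ by a positive smooth function, so being obstructed does not depend on this metric. If $m=\dim M$, then $\log p^2+t\psi$ is plurisubharmonic on the total space of $F$. Indeed, every nonvertical tangent vector is tangent to the graph of a local section, so every test function has nonnegative Levi form.

A seminorm bounded by $C$ on unit vectors is $C$-Lipschitz. Consequently an upper limit of locally uniformly bounded seminorms is again a seminorm on each fibre, and its values on a continuous section can be computed along that section. In particular, by Lemma~\ref{lem:P}(iii), an $(m,t)$-seminorm defined off a nowhere dense analytic set extends across it if it is bounded on unit vectors.

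\begin{lemma}\label{lem:formal}
Let $M$ be projective and $\OO(1)$ ample.
\begin{enumerate}
\item[(a)] An $(m,t)$-obstructed bundle is $(m',t')$-obstructed for $m'\ge m$ and $t'\le t$.
\item[(b)] $F(a)$ is $(m,t)$-obstructed if and only if $F$ is $(m,t-a)$-obstructed.
\item[(c)] An $(m,t)$-seminorm that vanishes on a subbundle descends to the quotient. Hence extensions of $(m,t)$-obstructed bundles are $(m,t)$-obstructed.
\item[(d)] For $t<0$, a globally generated bundle is $(1,t)$-obstructed.
\item[(e)] For $t<0$, a $(2,t)$-seminorm on $F$ vanishes on every holomorphic section of $F|_D$, for every hypersurface $D\subset M$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $\psi$ strictly plurisubharmonic. Then (a) is clear. For (b), send $p$ to $v\mapsto p(v\otimes e^a)/|e|^a$. Part (c) follows from the triangle inequality and local holomorphic splittings. For (d), if $p(s)\not\equiv0$ for a global section $s$, then at a maximum point of $p(s)$ the function $t\psi$ is a test function for $\log p(s)^2+t\psi$. Its Levi form is negative definite, which is impossible. Part (e) follows in the same way from Lemma~\ref{lem:P}(ii), after extending the section locally.
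\end{proof}

\subsection{The obstruction and its persistence}

\begin{proposition}\label{prop:hom}
Let $M$ be a projective manifold and $F$ an $(m,t)$-obstructed bundle on $M$, where $t=b/a$ with integers $a>0$ and $b$. Let $f:Z\to M$ be holomorphic, with $Z$ a compact connected manifold and $\dim f(Z)\ge m$. If $L$ is a line bundle with $L^a\simeq f^*\OO(b)$ and $G$ is semipositive, then
\[
 \Hom(G,f^*F^*\otimes L)=0.
\]
\end{proposition}

\begin{proof}
Suppose there is a nonzero morphism, and let $\alpha:f^*F\otimes L^{-1}\to G^*$ be its transpose. Give $L$ the metric induced from $\OO(1)$. For $z\in Z$ and $v\in F_{f(z)}$, put
\[
 p_z(v)=|\alpha(v\otimes e)|/|e|,\qquad 0\ne e\in L_z^{-1}.
\]
For a local holomorphic section $s$ of $F$, the function $\log p_z(s\circ f)^2+t\,\psi\circ f$ is plurisubharmonic. Thus $p_z$ is bounded on unit vectors and jointly upper semicontinuous, and it is nonzero for almost every $z$.

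Let $A$ be the image of the locus where $df$ has rank less than $\dim f(Z)$. It is analytic, of dimension less than $\dim f(Z)$. Over $x\notin A$ put $p=\max_{f(z)=x}p_z$, with $p=0$ if the fibre is empty. This function is upper semicontinuous because $f$ is proper. Let $\chi$ be a test function for $\log p(s)^2+t\psi$ at $x$, and let $z$ realise the maximum defining $p(s(x))$. Then $\chi\circ f$ is a test function for a plurisubharmonic function at $z$. So the Levi form of $\chi$ is nonnegative on $df(T_zZ)$, a space of dimension at least $m$. Extending $p$ across $A$ gives a nonzero $(m,t)$-seminorm on $F$, a contradiction.
\end{proof}

For the next statement, let $\mathcal M\to B$ be a holomorphic submersion onto a ball centred at $0$. Let $\mathcal M$ carry a Hermitian line bundle $\OO(1)$ and a holomorphic vector bundle $\mathcal F$, with restrictions $F_b$ to the fibres.

\begin{proposition}\label{prop:limit}
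Let $S\subset F_0$ be a holomorphic subbundle and $\widetilde S\subset\mathcal F$ a smooth subbundle extending it. Let $b_i\to0$, and let $p_i$ be $(m,t)$-seminorms on $F_{b_i}$. Assume that, locally uniformly on $\mathcal M$,
\[
 p_i=O(1)\ \text{on unit vectors of }\widetilde S,\qquad
 |b_i|\,p_i\to0\ \text{on unit vectors of }\mathcal F.
\]
Then the upper limit $p$ of the $p_i|_{\widetilde S}$ is an $(m,t)$-seminorm on $S$. It is nonzero if $p_i(v_i)=1$ for vectors $v_i$ in a compact subset of $\widetilde S$.
\end{proposition}

\begin{proof}
The function $p$ is upper semicontinuous and a seminorm on each fibre, and the last assertion is clear. In local product coordinates $(z,b)$, extend a holomorphic section $s$ of $S$ to a holomorphic section $\tilde s$ of $\mathcal F$. Its distance from $\widetilde S$ is $O(|b|)$. The two hypotheses therefore give
\[
 p(s(z))=\limsup_{i\to\infty,\ z'\to z}p_i\bigl(\tilde s(z',b_i)\bigr),
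\]
and Lemma~\ref{lem:P}(i) applies.
\end{proof}

Taking $S=F_0$ and normalising by the maximum on unit vectors, we obtain the following.

\begin{corollary}\label{cor:open}
If $\mathcal M\to B$ is proper and $F_0$ is $(m,t)$-obstructed, then so is $F_b$ for all small $b$.
\end{corollary}

\section{Symmetric powers on surfaces}\label{sec:surface}

Fix $k$, and an integer $b$ with $N=b^2\ge k+1$. On $\PP^2$, let
\[
 \Sigma=\{o_1,\dots,o_N\}=\{x_0^b=x_1^b=x_2^b\},\qquad
 \lambda=\frac1{9N},\qquad \tau=2\lambda<\frac1{4N}.
\]
A \emph{net} of degree $q$ is a triple $\varphi$ of forms of degree $q$ with no common zero. It defines a rank-two bundle $E_\varphi$ and its dual $F_\varphi$ by
\[
 0\to\OO(-q)\xrightarrow{\ \varphi\ }\OO^3\to E_\varphi\to0,\qquad
 F_\varphi=\{(x,a)\in\PP^2\times\C^3:a\cdot\varphi(x)=0\}.
\]
The members of the net are the curves $\Gamma_a=\{a\cdot\varphi=0\}$, $a\ne0$. We shall deform the torsion-free sheaves
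\[
 \EE_\varphi=E_\varphi\otimes\II_\Sigma .
\]
For a coherent sheaf $\EE$ on a projective space and a rational number $t$, we say that $\EE\langle t\rangle$ is ample if $\xi+tH$ is ample on $\Proj\Sym\EE$. Here $\xi$ is the tautological class and $H$ the hyperplane class. Ampleness on a fibre of a proper morphism is a Zariski-open condition on the base \cite[Theorem~1.2.17]{Laz}. Hence this notion is Zariski open in families of sheaves.

\subsection{An ample comparison sheaf}

\begin{proposition}\label{prop:ample}
There is a net $\varphi_1$, of some degree $q\ge N$, such that $\EE_{\varphi_1}\langle\lambda\rangle$ is ample.
\end{proposition}

\begin{proof}
Put $o=[0:0:1]$ and $\lambda_0=\lambda/b$, and choose $d\ge4$ with $d\lambda_0>1$. Among plane curves of degree $d$, those that are not integral have codimension $d-1\ge3$, and those singular at $o$ have codimension $3$. So all members of a general net $\varphi$ of degree $d$ are integral and have multiplicity at most one at $o$.

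Let $\sigma$ be the blow-up at $o$, with exceptional curve $e$. The morphism
\[
 \pi:\PP(\sigma^*F_\varphi)\to\PP^2,\qquad (x,[a])\mapsto[a],
\]
pulls the hyperplane class back to $\xi$, and its fibres are the curves $\sigma^{-1}(\Gamma_a)$. The class $\lambda_0H-e$ has degree $1$ on $e$, and degree at least $d\lambda_0-1>0$ on the strict transform of $\Gamma_a$. It is thus ample on every fibre of $\pi$. By \cite[Theorem~1.7.8 and Proposition~1.7.10]{Laz}, the class $\xi+(\lambda_0H-e)/l$ is ample for every large integer $l$.

The power map $[x_0^l:x_1^l:x_2^l]$ lifts to a finite endomorphism of the blow-up, which multiplies $H$ and $e$ by $l$. Hence, for $\varphi'=\varphi(x_0^l,x_1^l,x_2^l)$, the class $\xi-e+\lambda_0H$ is ample on $\PP(\sigma^*F_{\varphi'})$. The surjection $\sigma^*\II_o\to\OO(-e)$ defines a morphism
\[
 \PP(\sigma^*F_{\varphi'})\longrightarrow\Proj\Sym(E_{\varphi'}\otimes\II_o)
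\]
that pulls the tautological class back to $\xi-e$. It is an isomorphism away from $o$, and over $o$ it is the Segre embedding $\PP^1\times\PP^1\to\PP^3$. The target is the union of the image and of this $\PP^3$. Ampleness can be checked on reduced irreducible components, so $(E_{\varphi'}\otimes\II_o)\langle\lambda_0\rangle$ is ample.

Finally, the finite flat map $g=[x_0^b-x_2^b:x_1^b-x_2^b:x_2^b]$ satisfies $g^*\II_o=\II_\Sigma$ and $g^*H=bH$. Take $\varphi_1=\varphi'\circ g$, with $l\ge N$.
\end{proof}

We keep this value of $q$ for the rest of the section.

\subsection{A net with many special pencils}

\begin{proposition}\label{prop:net}
There is a net $\varphi_0$ of degree $q$ with the following property. Let $1\le j\le k$, and let $p$ be a $(2,j\tau)$-seminorm on $S^jF_{\varphi_0}$ over $\PP^2\setminus\Sigma$. If
\begin{equation}\label{eq:decay}
 p(v)\le C\operatorname{dist}(x,\Sigma)^{j/2}\,|v|\qquad(v\in S^jF_{\varphi_0,x})
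\end{equation}
near $\Sigma$, for a background metric that is smooth on $\PP^2$, then $p=0$.
\end{proposition}

\begin{proof}
Put $\mu=\lfloor q/N\rfloor\ge q/(2N)$. Let $V$ be the space of forms of degree $q$ vanishing to order at least $\mu$ on $\Sigma$. Products of linear forms show that $V$ has no base point outside $\Sigma$. They also provide forms $u_i$ of degree $q$ with $u_i(o_i)\ne0$ that vanish to order at least $\mu$ at the other points of $\Sigma$. Choose pairwise nonproportional vectors $c_1,\dots,c_N\in\C^3$ and set
\[
 \varphi_0=\sum_iu_ic_i+w,\qquad w\in V^3\ \text{general}.
\]
This triple does not vanish on $\Sigma$. Vanishing at a given point outside $\Sigma$ imposes three independent conditions on $w$. So $\varphi_0$ is a net.

Fix $i$, and let $a\ne0$ satisfy $a\cdot c_i=0$. Then $\Gamma_a$ has multiplicity at least $\mu$ at $o_i$. Some irreducible component $\Gamma$ therefore satisfies
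\[
 \mult_{o_i}\Gamma\ge\frac{\deg\Gamma}{2N}.
\]
The constant vector $a$ is a section of $F_{\varphi_0}$ along $\Gamma$. Suppose that $p(a^j)\not\equiv0$ on $\Gamma\setminus\Sigma$. By \eqref{eq:decay}, the local subharmonic functions $\log p(a^j)^2+j\tau\psi$ extend to the whole normalisation of $\Gamma$. Applying $\frac{\sqrt{-1}}{2\pi}\partial\bar\partial$ gives a positive measure of total mass $j\tau\deg\Gamma$. Again by \eqref{eq:decay}, its mass over $o_i$ is at least $\frac j2\mult_{o_i}\Gamma\ge j\deg\Gamma/(4N)$. This contradicts $\tau<1/(4N)$. Hence $p(a^j)=0$ on $\Gamma\setminus\Sigma$.

The cross product $v_i=c_i\times\varphi_0$ is a section of $F_{\varphi_0}(q)$, and it is proportional to $a$ along $\Gamma_a$. In local frames of $\OO(q)$, the function $p(v_i^j)$ thus vanishes on a component of every member of the pencil $\{\Gamma_a:a\cdot c_i=0\}$. By Fubini's theorem it vanishes on a set of positive measure. Its logarithm is plurisubharmonic up to a smooth function, so it vanishes identically.

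The map $\PP^2\to\PP^2$ defined by $\varphi_0$ is surjective. For general $x$, the point $[\varphi_0(x)]$ lies on no line joining two of the $[c_i]$, so the vectors $v_i(x)$ are pairwise nonproportional. Since $F_{\varphi_0}$ has rank two and $N\ge j+1$, their $j$th powers span $S^jF_{\varphi_0,x}$. The triangle inequality gives $p=0$ over a Zariski-open set, and hence everywhere.
\end{proof}

\subsection{Smoothing a singular point}

We now show that \eqref{eq:decay} is forced by a suitable smoothing. Let $\B\subset\C^2$ be a closed ball centred at $0$, with coordinate column $z=(x,y)^t$. Write $w\in\Mat_2(\C)$ as a pair of columns $(\alpha,\beta)$. Let $\Lambda(z,\eta):\Mat_2(\C)\to\C^2$ be linear maps, holomorphic near $\B\times\{0\}\subset\C^2\times\C$, with
\begin{equation}\label{eq:Lambda}
 \Lambda(0,0)w=A\alpha+B\beta,\qquad
 A=\begin{pmatrix}0&1\\0&0\end{pmatrix},\quad
 B=\begin{pmatrix}0&0\\1&0\end{pmatrix}.
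\end{equation}
These two matrices have no common left eigenvector and no common right eigenvector. Put
\[
 V_\eta=\{(z,w)\in\B\times\Mat_2(\C):wz=\eta\,\Lambda(z,\eta)w\}.
\]
Over $\B\setminus\{0\}$, the bundle $V_0$ is trivialised by the vectors $w(z,\gamma)=(y\gamma,-x\gamma)$, $\gamma\in\C^2$.

\begin{lemma}\label{lem:bubble}
For small $\eta\ne0$, the space $V_\eta$ is a rank-two bundle over $\B$. Let $0\ne\eta_i\to0$, and let $p_i$ be $(2,0)$-seminorms on $S^jV_{\eta_i}$, defined near $\B$ and uniformly bounded on unit vectors over $\partial\B$. Then they are locally uniformly bounded on unit vectors over $\B\setminus\{0\}$, and their upper limit $p$ satisfies
\[
 p\bigl(w(z,\gamma)^j\bigr)=O(|z|^{j/2})\qquad(z\to0)
\]
for every $\gamma\in\C^2$.
\end{lemma}

\begin{proof}
The equations of $V_\eta$ have the $2\times4$ matrix $(xI,yI)-\eta\Lambda$. Suppose that its rank drops along a sequence with $0\ne\eta\to0$. Then $z=O(\eta)$. After dividing by $\eta$ and taking a limit, some matrix $(x'I-A,\,y'I-B)$ has rank less than two. This would give a common left eigenvector, so the first assertion holds.

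Cramer's rule gives four sections of the kernel, holomorphic in $(z,\eta)$, that span it wherever the rank is two. By the maximum principle, $p_i$ is uniformly bounded over $\B$ on all products of $j$ of these sections. This proves the second assertion.

For the estimate, set $\Phi(z,\eta,w)=\adj(w)\Lambda(z,\eta)w$, where $\adj(w)$ is the adjugate matrix. On $V_\eta$ we have
\begin{equation}\label{eq:fixed}
 (\det w)\,z=\eta\,\Phi(z,\eta,w),
\end{equation}
and this is equivalent to the defining equation when $\det w\ne0$. Both $\Phi$ and its $z$-derivative are bounded by $C|w|^2$.

Fix $\gamma\ne0$. For $z\neq0$, the kernel of $\adj w(z,\gamma)$ is $\C\gamma$. Hence $\Phi(0,0,w(z,\gamma))\ne0$ precisely when $yA\gamma-xB\gamma\notin\C\gamma$. Since $\gamma$ is not a common eigenvector, this holds for all $z$ outside one line. Choose
\[
 w_1=w(z_1,\gamma),\qquad w_2=w(z_2,\gamma')
\]
with this property, such that $\gamma,\gamma'$ are independent and $z_1,z_2$ are independent. Then $\det(w_1+\zeta w_2)$ is a nonzero multiple of $\zeta$. There are a smaller closed ball $\B'$, a constant $c>0$ and an open neighbourhood $\Omega$ of $\{[w_1],[w_2]\}$ in $\PP(\Mat_2(\C))$ such that
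\begin{equation}\label{eq:lower}
 |\Phi(z,\eta,w)|\ge c|w|^2\qquad(z\in\B',\ [w]\in\Omega,\ \eta\text{ small}).
\end{equation}

Fix a large constant $K$, write $\eta=\eta_i$, and put
\[
 D_\eta=\{[w]:|\det w|\ge K|\eta||w|^2\}.
\]
For $[w]\in D_\eta$, the map $z\mapsto\eta\Phi(z,\eta,w)/\det w$ is a contraction of $\B'$. So there is a unique $z_\eta(w)\in\B'$ with $(z_\eta(w),w)\in V_\eta$, and it depends holomorphically on $[w]$. Evaluating $p_i$ over this point, define
\[
 R([w])=p_i(w^j)\left(\frac{|\eta|}{|\det w|}\right)^{j/2}.
\]
This function is upper semicontinuous on $D_\eta$, and its logarithm is plurisubharmonic in the interior.

Choose a small neighbourhood $\Omega_1\subset\Omega$ of $[w_1]$ such that every line $\ell$ joining $[w_2]$ to a point of $\overline{\Omega}_1$ meets the quadric $\det w=0$ only inside $\Omega$. By compactness, for small $\eta$ the boundary of $\ell\cap D_\eta$ in $\ell$ lies in $\Omega$, for all these lines. On that boundary $|\det w|=K|\eta||w|^2$, so \eqref{eq:fixed} and \eqref{eq:lower} give $|z_\eta(w)|\ge c/K$. By the second assertion, $R$ is bounded there, independently of $i$ and $\ell$. The maximum principle gives the same bound on $\ell\cap D_\eta$.

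Now let $(z,w)\in V_\eta$, with $[w]\in\Omega_1$, $z\in\B'$ and $0<|z|<c/K$. By \eqref{eq:fixed} and \eqref{eq:lower}, we have $[w]\in D_\eta$, and thus $z=z_\eta(w)$. Moreover $|\det w|/|\eta|\le C|w|^2/|z|$. The bound on $R$ yields
\[
 p_i(w^j)\le C'|w|^j|z|^{-j/2}.
\]
Since $|w(z,\gamma)|=|z||\gamma|$, passing to the upper limit proves the required estimate for small $z$ in an open cone around $\C z_1$.

Finally, $u(z)=\log p(w(z,\gamma)^j)$ is plurisubharmonic on a punctured ball in $\C^2$, so it extends across $0$. If $u\not\equiv-\infty$, its Lelong number at $0$ equals that of its restriction to almost every line through $0$ \cite{Siu}. This number is therefore at least $j/2$, and so $u\le\frac j2\log|z|+O(1)$.
\end{proof}

\subsection{Deformations and the ample locus}

\begin{proposition}\label{prop:plane}
There is a rank-two bundle $E_2$ on $\PP^2$ such that $E_2\langle\lambda\rangle$ is ample and $S^jE_2^*$ is $(2,j\tau)$-obstructed for $1\le j\le k$.
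\end{proposition}

\begin{proof}
For any net $\varphi$ we have $\mathcal Hom(\EE_\varphi,\EE_\varphi)=\mathcal End(E_\varphi)$. Since $E_\varphi$ is globally generated and $H^0(E_\varphi(-3))=0$, there is no nonzero map $E_\varphi\to E_\varphi(-3)$. Serre duality gives
\begin{equation}\label{eq:unobstructed}
 \Ext^2(\EE_\varphi,\EE_\varphi)=0,\qquad H^2\bigl(\mathcal Hom(\EE_\varphi,\EE_\varphi)\bigr)=0.
\end{equation}

Choose $m$ such that, for all nets of degree $q$, the sheaf $\EE_\varphi(m)$ is globally generated and has no higher cohomology. A basis of its sections gives a point
\[
 0\to\mathcal K\to\OO(-m)^{\oplus h}\to\EE_\varphi\to0
\]
of a Quot scheme. The long exact sequence shows that $\Ext^1(\mathcal K,\EE_\varphi)=0$ and that the map $\Hom(\mathcal K,\EE_\varphi)\to\Ext^1(\EE_\varphi,\EE_\varphi)$ is onto. Thus the Quot scheme is smooth at this point \cite[Propositions~2.2.7 and~2.2.8]{HL}, and its Kodaira--Spencer map is surjective. The pairs consisting of a net and a basis form an irreducible variety. So all these points lie in one connected component $Q$ of the smooth locus. By Proposition~\ref{prop:ample}, the locus $Q^+$ where $\EE\langle\lambda\rangle$ is ample is nonempty and Zariski open. It is therefore analytically dense in $Q$.

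At a point of $\Sigma$, choose coordinates $(x,y)$ and a frame of $E_{\varphi_0}$. We get the resolution
\[
 0\to\OO^2\to\OO^2\oplus\OO^2\to\EE_{\varphi_0}\to0,\qquad
 e\mapsto(xe,ye),\quad(e,e')\mapsto ye-xe'.
\]
It identifies the stalk of $\mathcal Ext^1(\EE_{\varphi_0},\EE_{\varphi_0})$ with the space of constant $4\times2$ matrices. Along a holomorphic disc $\eta\mapsto\EE_\eta$ in $Q$ centred at $\EE_{\varphi_0}$, the resolution lifts by flatness. The transpose of the lifted first map has the form $(xI,yI)-\eta\Lambda(z,\eta)$. Up to sign, $\Lambda(0,0)^t$ is the local image of the Kodaira--Spencer class. By \eqref{eq:unobstructed} and the local-to-global spectral sequence, the map
\[
 \Ext^1(\EE_{\varphi_0},\EE_{\varphi_0})\to H^0\bigl(\mathcal Ext^1(\EE_{\varphi_0},\EE_{\varphi_0})\bigr)
\]
is onto. We can therefore choose the disc so that \eqref{eq:Lambda} holds at every point of $\Sigma$.

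By Lemma~\ref{lem:bubble}, the sheaf $\EE_\eta$ is locally free for small $\eta\ne0$. Over a small ball around each point of $\Sigma$ its dual is $V_\eta$. At $\eta=0$, the vector $w(z,\gamma)$ is the element of $F_{\varphi_0}$ with coordinates $\gamma$ in the dual frame.

We claim that $S^j\EE_\eta^*$ is $(2,j\tau)$-obstructed for $1\le j\le k$ and all small $\eta\ne0$. Otherwise, for some $j$, there are nonzero $(2,j\tau)$-seminorms $p_i$ along a sequence $0\ne\eta_i\to0$. By plurisubharmonicity, they cannot vanish over an open set. Normalise them to have maximum $1$ on the unit vectors over the complement of the open balls. On each ball, apply Lemma~\ref{lem:bubble} to $e^{j\tau\psi/2}p_i$. Together with Proposition~\ref{prop:limit}, it shows that the upper limit is a nonzero $(2,j\tau)$-seminorm on $S^jF_{\varphi_0}$ over $\PP^2\setminus\Sigma$. This seminorm satisfies \eqref{eq:decay}, because finitely many powers $\gamma^j$ span $S^j\C^2$. That contradicts Proposition~\ref{prop:net} and proves the claim.

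By Corollary~\ref{cor:open}, a nonempty analytically open subset of $Q$ consists of vector bundles with these $k$ obstructions. Let $E_2$ be a point of its intersection with $Q^+$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $L$ be very ample on $X$. Three general sections of $L^{9Nk}$ define a finite morphism $g:X\to\PP^2$. As $9Nk\lambda=k$, the bundle $E'=g^*E_2\otimes L^k$ is ample. So is
\[
 E=E'\oplus L^{\oplus(r-2)}.
\]
Let $\nu$ be as in the theorem. Let $j$ be its last nonzero part, and $\nu'$ the partition obtained by deleting this part. By the decomposition of a Schur power of a direct sum and Pieri's rule \cite[Lecture~6]{FH}, the bundle $S^jE'\otimes S^{\nu'}(L^{\oplus(r-2)})$ is a direct summand of $S^\nu E$. It is nonzero because $\nu'$ has at most $r-2$ parts. Hence there is a surjection
\[
 S^\nu E\longrightarrow g^*S^jE_2\otimes L^{jk+|\nu|-j}.
\]
We have $(jk+|\nu|-j)/(9Nk)\le j\tau$. By Proposition~\ref{prop:plane}, Lemma~\ref{lem:formal}(a) and Proposition~\ref{prop:hom}, the target receives no nonzero map from a semipositive bundle. Thus $S^\nu E$ is not semipositive.
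\end{proof}

\section{Tensor powers in every dimension}\label{sec:tensor}

Fix $n\ge2$ and $k\ge1$. Let $W_d$ be the space of forms of degree $d$ on $\PP^n$, and let
\[
 M_d=\ker\bigl(W_d\otimes\OO\to\OO(d)\bigr)
\]
be the syzygy bundle.

\begin{proposition}\label{prop:syzygy}
For $d$ sufficiently large in terms of $n$ and $k$, the bundle $\rho^*M_d^{\otimes j}$ is $(2,t)$-obstructed for every finite morphism $\rho:\PP^n\to\PP^n$, every $t<0$ and $1\le j\le k$.
\end{proposition}

\begin{proof}
Let $U$ be the space of linear forms vanishing at a point $x$. Regard $(\Sym U)^{\otimes j}$ as the ring of polynomials on $(U^*)^j$. The common zeros of the elements $\ell\otimes\dots\otimes\ell$, $\ell\in U$, are the tuples with at least one zero entry. By the Nullstellensatz there is $e=e(n,k)\ge1$ such that the ideal they generate contains $(S^eU)^{\otimes j}$, for each $j\le k$. Take $d\ge(k+1)e$.

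Let $M'\subset M_d$ be the subbundle of forms vanishing to order at least $e$ at the base point, so that $M'_x=S^eU\cdot W_{d-e}$. Then $(M'_x)^{\otimes j}$ lies in the span of the tensors
\[
 \ell g_1\otimes\dots\otimes\ell g_j,\qquad \ell\in U\setminus\{0\},\quad g_1,\dots,g_j\in W_{d-1}.
\]
Each of these is a section of $\rho^*M_d^{\otimes j}$ over the hypersurface $\{\ell\circ\rho=0\}$. By Lemma~\ref{lem:formal}(e), every $(2,t)$-seminorm on $\rho^*M_d^{\otimes j}$ vanishes on $\rho^*(M')^{\otimes j}$.

It remains to treat the quotient. The bundle $M'$ is a quotient of $S^e(\Omega^1_{\PP^n}(1))\otimes W_{d-e}$, and $\Omega^1_{\PP^n}(2)$ is globally generated. So $M'(e)$ is globally generated. The bundle $M_d/M'$ is filtered with factors $(S^i\Omega^1_{\PP^n})(d)$, $1\le i<e$, which stay globally generated after twisting by $\OO(2e-d)$. Thus $M_d^{\otimes j}/(M')^{\otimes j}$ is filtered by tensor products with at least one such factor and at most $k-1$ factors $M'$. They are globally generated, since $d-2e\ge(k-1)e$. Parts (a), (c) and (d) of Lemma~\ref{lem:formal} finish the proof.
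\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tensor}]
Let $n=\dim X$, take $d$ as above, and put $R=n\dim W_d$. Choose $\rho$ so that $\rho^*\OO(d)=\OO(q)$ with $q\ge R$. The surjections $T:\OO^R\to\OO(q)^n$ form a Zariski-open subset of $\Hom(\C^R,W_q^n)$. Write $F_T=\ker T$. For one such surjection $T_0$ we have $F_{T_0}=(\rho^*M_d)^{\oplus n}$.

We first check, by the usual argument for generic cokernels \cite[\S6.3]{Laz}, that $F_T^*$ is ample for general $T$. The $n$-tuples in $W_q^n$ with infinitely many common zeros form a cone of codimension at least $q+1$. Indeed, in such a tuple, the first form that fails to lower the dimension vanishes on a positive-dimensional component of the zero set of the preceding ones, and this imposes at least $q+1$ conditions. Since $q\ge R$, a general $T$ maps $\C^R\setminus\{0\}$ outside this cone. Then $\PP(F_T)\to\PP^{R-1}$ is finite, and $F_T^*$ is ample.

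There is thus an integer $l\ge1$ such that $F_T^*\langle-1/l\rangle$ is ample for one $T$, and hence for a dense set of $T$. By Proposition~\ref{prop:syzygy} and Corollary~\ref{cor:open}, we may choose such a $T$ so close to $T_0$ that $F_T^{\otimes j}$ is $(2,-j/l)$-obstructed for $1\le j\le k$. Let $L$ be very ample on $X$, and let $g:X\to\PP^n$ be finite with $g^*\OO(1)=L^l$. Then $E=g^*F_T^*\otimes L^{-1}$ is ample. Proposition~\ref{prop:hom}, applied to the map $g\circ f$ and the line bundle $f^*L^{-j}$, gives the vanishing.
\end{proof}

\section{Cotangent bundles of complete intersections}\label{sec:ci}

Fix $0<\varepsilon<1$. Call a smooth equidimensional subvariety $Y$ of a projective space \emph{good} if
\[
 T_Y^{\otimes j}\ \text{is $(j+1,\,j-\varepsilon)$-obstructed for every }j\ge0.
\]
The condition is automatic for $j\ge\dim Y$, and we count the empty set as good. By Corollary~\ref{cor:open}, being good is open in smooth families. Projective space is good by Lemma~\ref{lem:formal}, because $T_{\PP^N}(-1)$ is globally generated.

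\subsection{Elementary modifications and cyclic covers}

\begin{lemma}\label{lem:modify}
Let $Y\subset\PP^N$ be smooth, and let $D=Y\cap\{x_N=0\}$ be a transverse hyperplane section with local equation $y$. Let $F$ be a bundle on $Y$ and $S\subset F|_D$ an $(m-1,t)$-obstructed subbundle, where $m\ge2$. Let $F'\supset F$ be the bundle whose local sections are the quotients $s/y$, where $s$ is a section of $F$ with $s|_D\in S$. Then every $(m,t)$-seminorm $p$ on $F$ agrees off $D$ with an $(m,t)$-seminorm on $F'$.
\end{lemma}

\begin{proof}
Extend $S$ to a smooth subbundle $\widetilde S$ of $F$ near $D$. Write $x'=(x_0,\dots,x_{N-1})$. For small $b\in\C^N$, the sections $D_b=Y\cap\{x_N=b\cdot x'\}$ form a smooth proper family. By Lemma~\ref{lem:P}(ii), $p$ restricts to an $(m-1,t)$-seminorm on each $F|_{D_b}$. Let $a(b)$ be its maximum on the unit vectors of $\widetilde S|_{D_b}$.

Suppose that $a(b_i)/|b_i|\to\infty$ along a sequence $0\ne b_i\to0$. Then Proposition~\ref{prop:limit} applies to the restrictions of $p/a(b_i)$ to $D_{b_i}$. It gives a nonzero $(m-1,t)$-seminorm on $S$, contrary to the hypothesis. So $a(b)=O(|b|)$ as $0\ne b\to0$.

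A point $x\notin D$ close to $D$ lies on some $D_b$ with $|b|=|x_N|/|x'|$. Therefore $p=O(|y|)$ on unit vectors of $\widetilde S$ off $D$. A section $s$ with $s|_D\in S$ is at distance $O(|y|)$ from $\widetilde S$, so $p(s)=O(|y|)$. Hence $p$ is bounded on unit vectors of $F'$ off $D$, and it extends across $D$.
\end{proof}

\begin{proposition}\label{prop:cover}
Let $Y'\subset\PP^{N-1}$ be smooth, and let $g$ be a form of degree $d\ge2$ that cuts out a smooth divisor $D$ on $Y'$ transversally. Let $Y\subset\PP^N$ be the hypersurface $x_N^d+g=0$ in the cone over $Y'$. If $Y'$ and $D$ are good, then so is $Y$.
\end{proposition}

\begin{proof}
The projection $\pi:Y\to Y'$ is a cyclic cover, with $\pi^*\OO(1)=\OO(1)$. We use the pulled-back metric on this bundle, and identify $D$ with $Y\cap\{x_N=0\}$. Along $D$, the line $\ker d\pi$ is complementary to $T_D$, so
\[
 T_Y|_D=T_D\oplus\OO_D(1).
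\]
The case $j=0$ is Lemma~\ref{lem:formal}(d). Let $j\ge1$ and $t=j-\varepsilon$. For $l\ge0$, the bundle $T_Y^{\otimes j}(l)|_D$ is a direct sum of copies of the bundles
\begin{equation}\label{eq:summands}
 T_D^{\otimes(j-a)}(a+l),\qquad0\le a\le j.
\end{equation}
As $D$ is good, Lemma~\ref{lem:formal}(a),(b) shows that all of these are $(j+1,t)$-obstructed. Those with $a\ge1$ are even $(j,t)$-obstructed.

Using $d\pi$, consider the sheaves of meromorphic tensors
\[
 F_l=T_Y^{\otimes j}(lD)\cap\pi^*T_{Y'}^{\otimes j},\qquad0\le l\le j(d-1).
\]
Near $D$, take coordinates $(y,w)$ in which $\pi(y,w)=(y^d,w)$. For a tensor product $e$ of $j$ coordinate vector fields, let $a(e)$ be the number of factors $\partial_y$. Then $F_l$ has the local basis
\[
 y^{-\min\{l,\;(d-1)a(e)\}}\,e.
\]
In particular $F_0=T_Y^{\otimes j}$ and $F_{j(d-1)}=\pi^*T_{Y'}^{\otimes j}$. The bundle $F_{l+1}$ is obtained from $F_l$ as in Lemma~\ref{lem:modify}, using the subbundle $S_l\subset F_l|_D$ spanned by the $y^{-l}e$ with $(d-1)a(e)>l$. The natural map $F_l|_D\to T_Y^{\otimes j}(l)|_D$ identifies $S_l$ with the sum of the summands \eqref{eq:summands} for which $(d-1)a>l$. All of them have $a\ge1$, so $S_l$ is $(j,t)$-obstructed.

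Let $p$ be a $(j+1,t)$-seminorm on $T_Y^{\otimes j}$. Applying Lemma~\ref{lem:modify} repeatedly, we see that off $D$ it is bounded on unit vectors of $\pi^*T_{Y'}^{\otimes j}$. Its maximum over the $d$ sheets is thus a $(j+1,t)$-seminorm on $T_{Y'}^{\otimes j}$ over $Y'\setminus D$ that extends to $Y'$. Since $Y'$ is good, $p$ vanishes off $D$. By the last assertion of Lemma~\ref{lem:P}(ii), the restriction of $p$ to $D$ is then a $(j+1,t)$-seminorm. It vanishes by \eqref{eq:summands} with $l=0$.
\end{proof}

\subsection{Diagonal equations}

Equations of Fermat type are a standard tool for producing symmetric differentials \cite{Brotbek,Xie,BD}. Here they supply the obstructed members of the family.

\begin{proposition}\label{prop:diagonal}
Let $d_1,\dots,d_c\ge2$. For every $N\ge0$ there are forms $f_1,\dots,f_c$ of these degrees on $\PP^N$ such that, for every $I\subset\{1,\dots,c\}$, the equations $f_i=0$, $i\in I$, are transverse and define a good variety $Y_I$, possibly empty.
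\end{proposition}

\begin{proof}
For $N=0$ take $f_i=x_0^{d_i}$. Suppose that $g_1,\dots,g_c$ have been found on $\PP^{N-1}$, with varieties $Y'_I$. For $\eta>0$, set
\[
 f_i=g_i+(\eta^ix_N)^{d_i}.
\]
The variety $Y_\emptyset=\PP^N$ is good. Let $I\ne\emptyset$, and let $h=\min I$. After rescaling $x_N$, the equations of $Y_I$ become
\[
 g_i+(\eta^{i-h}x_N)^{d_i}=0\qquad(i\in I).
\]
At $\eta=0$ these are $g_h+x_N^{d_h}=0$ and $g_i=0$ for $i\in I\setminus\{h\}$. This system is transverse. It defines the cyclic cover of $Y'_{I\setminus\{h\}}$ branched along $Y'_I$, which is good by Proposition~\ref{prop:cover}. Both properties are open and invariant under projective transformations. Since there are finitely many subsets $I$, every sufficiently small $\eta>0$ works.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ci}]
By Proposition~\ref{prop:diagonal} with $N=n+c$, the good complete intersections of the given multidegree form a nonempty open set $U$. For $Y\in U$ and $j\ge1$, the bundle $T_Y^{\otimes j}$ is $(j+1,0)$-obstructed, because $j-\varepsilon>0$. Proposition~\ref{prop:hom} gives the vanishing. Since $\Omega^j_Y$ embeds in $(\Omega^1_Y)^{\otimes j}$, it is not semipositive for $1\le j<n$.

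If $c\ge n$ and the degrees are sufficiently large, $\Omega^1_Y$ is ample on a nonempty Zariski-open subset of the irreducible parameter space \cite{Xie,BD}. Replace $U$ by its intersection with this subset.
\end{proof}

\begin{remark}
The proof is quantitative. Let $\omega$ be the Levi form of the Fubini--Study weight of $\OO(1)$. Every smooth Hermitian metric on a good $Y$ has a unit tangent vector $v$ such that
\[
 \langle R(u,\bar u)v,v\rangle>(1-\varepsilon)\,\omega(u,\bar u)
\]
for all nonzero $u$ in some hyperplane. Otherwise $(1-\varepsilon)\omega-\langle Rv,v\rangle$ would always have two nonnegative eigenvalues, and the norm would be a $(2,1-\varepsilon)$-seminorm on $T_Y$. For $n\ge3$ the constant $1-\varepsilon$ cannot be raised to $1$, since the induced Fubini--Study metric satisfies $\langle R(u,\bar u)v,v\rangle\le\omega(u,\bar u)$ for $u\perp v$.
\end{remark}

\section{An open question}\label{sec:question}

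Theorem~\ref{thm:main} covers every Schur power of positive weight that contains no factor $\det E$. In rank two the remaining ones are always Griffiths positive \cite{LSY}, so the classification is complete. Our arguments do not decide the remaining ones in higher rank.

\begin{question}
Let $E$ be an ample bundle of rank $r\ge3$ on a smooth projective surface. Is $S^\nu E\otimes\det E$ Griffiths positive for every partition $\nu$ with at most $r$ parts?
\end{question}

A positive answer would show that the condition on $\nu$ in Theorem~\ref{thm:main} is optimal in every rank.

\begin{thebibliography}{99}

\bibitem{Berndtsson} B.~Berndtsson, \emph{Curvature of vector bundles associated to holomorphic fibrations}, Ann. of Math. \textbf{169} (2009), 531--560.

\bibitem{BP} B.~Berndtsson and M.~P\u aun, \emph{Bergman kernels and the pseudoeffectivity of relative canonical bundles}, Duke Math. J. \textbf{145} (2008), 341--378.

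\bibitem{Brotbek} D.~Brotbek, \emph{Symmetric differential forms on complete intersection varieties and applications}, Math. Ann. \textbf{366} (2016), 417--446.

\bibitem{BD} D.~Brotbek and L.~Darondeau, \emph{Complete intersection varieties with ample cotangent bundles}, Invent. Math. \textbf{212} (2018), 913--940.

\bibitem{DX} Y.-H.~Du and S.-Y.~Xie, \emph{Ample vector bundles without Griffiths-semipositive metrics}, arXiv:2609.26504.

\bibitem{FH} W.~Fulton and J.~Harris, \emph{Representation Theory: A First Course}, Springer, 1991.

\bibitem{Griffiths} P.~A.~Griffiths, \emph{Hermitian differential geometry, Chern classes, and positive vector bundles}, in: Global Analysis (Papers in Honor of K.~Kodaira), Univ. Tokyo Press, 1969, 185--251.

\bibitem{HM} L.~R.~Hunt and J.~J.~Murray, \emph{$q$-plurisubharmonic functions and a generalized Dirichlet problem}, Michigan Math. J. \textbf{25} (1978), 299--316.

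\bibitem{HL} D.~Huybrechts and M.~Lehn, \emph{The Geometry of Moduli Spaces of Sheaves}, 2nd ed., Cambridge Univ. Press, 2010.

\bibitem{Laz} R.~Lazarsfeld, \emph{Positivity in Algebraic Geometry I, II}, Springer, 2004.

\bibitem{LSY} K.~Liu, X.~Sun and X.~Yang, \emph{Positivity and vanishing theorems for ample vector bundles}, J. Algebraic Geom. \textbf{22} (2013), 303--331.

\bibitem{LW} K.~Liu and X.~Wan, \emph{Stable ample vector bundles without semipositive Kobayashi curvature}, arXiv:2609.37309.

\bibitem{Mohsen} J.-P.~Mohsen, \emph{Construction of negatively curved complete intersections}, Duke Math. J. \textbf{171} (2022), 1843--1878.

\bibitem{MT} C.~Mourougane and S.~Takayama, \emph{Hodge metrics and positivity of direct images}, J. Reine Angew. Math. \textbf{606} (2007), 167--178.

\bibitem{OpenAI} OpenAI, \emph{Ample rank-two bundles on the quadric surface without Griffiths-positive metrics}, preprint, September 24, 2026, \url{https://github.com/openai/math}.

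\bibitem{Siu} Y.-T.~Siu, \emph{Analyticity of sets associated to Lelong numbers and the extension of closed positive currents}, Invent. Math. \textbf{27} (1974), 53--156.

\bibitem{Umemura} H.~Umemura, \emph{Some results in the theory of vector bundles}, Nagoya Math. J. \textbf{52} (1973), 97--128.

\bibitem{Xie} S.-Y.~Xie, \emph{On the ampleness of the cotangent bundles of complete intersections}, Invent. Math. \textbf{212} (2018), 941--996.

\end{thebibliography}
\end{document}
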